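\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title[Regularity of sub-Riemannian length minimizers]
{Regularity of sub-Riemannian length minimizers.\\ Rank 2 up to step 7, any rank up to step 5.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the regularity of length minimizers of smooth sub-Riemannian structures. We prove that they are of class $C^1$ if the rank is 2 and the step is at most 7, and of class $C^{1,\alpha}$ if the rank is arbitrary and the step is at most 5. The bounds previously known for general structures were step 4 in rank 2 and step 2 in arbitrary rank.
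\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the time-optimal trajectories of the system
\begin{equation}\label{system}
\dot q=\sum_{i=1}^r u_iX_i(q),\qquad q\in M,\quad u_1^2+\dots+u_r^2\le1,
\end{equation}
where $X_1,\dots,X_r$ are smooth bracket-generating vector fields on an $n$-dimensional manifold $M$. These trajectories are the length minimizers of a sub-Riemannian structure of rank $r$, parametrized by arclength. Their regularity has been a central problem of the theory since Montgomery discovered strictly abnormal minimizers \cite{Mo}; see \cite[Problem II]{A} and \cite{ABB}. The basic question is whether they are of class $C^1$.

If the step is at most 2, all minimizers are smooth, by the Goh condition \cite{AS}. The same is true in Carnot groups of step 3 \cite{TY,LLMV}. For general structures of step 3, to our knowledge, even the $C^1$ regularity was open. In any step, minimizers have no corners \cite{HL1}, they admit a tangent line at each point \cite{MPV}, and their controls satisfy a H\"older condition in $L^p$ \cite{LZ}. None of these properties implies that the control is continuous.

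More is known for $r=2$. Barilari, Chitour, Jean, Prandi and Sigalotti proved that minimizers are $C^1$ if the step is at most 4 \cite{BCJPS}. They are also $C^1$ for analytic structures in dimension 3 \cite{BFPR} and for metabelian distributions \cite{LPS}. On the other hand, minimizers need not be smooth \cite{C7,RSS}. Cavallucci, Le Donne and Nicolussi Golo have recently found a non-smooth one, with H\"older control, in a Carnot group of rank 2 and step 5 \cite{CLN}. Step 5 is also the first case not covered by \cite{BCJPS}.

Here we answer the question positively for $r=2$ up to step 7, for any $r$ up to step 5, and for all Carnot groups up to step 6. We assume neither analyticity nor equiregularity. Higher steps are not settled in this paper.

The result follows from two more precise statements, Theorems \ref{thm:lift} and \ref{thm:nolift}, which hold in any step. The first treats minimizers with an extremal lift that annihilates all brackets up to a given length. It uses the method devised by Agrachev and Biolo for time-optimal problems with control in a disk \cite{AB}. One passes to polar coordinates around the locus where two switching functions vanish, rescales the time by the radius, and finds the one-sided limits of the control among the equilibria on the blown-up circle. A change of time of this kind also appears in \cite{BCJPS}, which is the closest earlier work. To discard non-optimal solutions we use an argument of Hakavuori and Le Donne on infinite geodesics \cite{HL2}.

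The second statement treats all other minimizers. We shorten a small arc and then restore the endpoint, a scheme that goes back to Leonardi and Monti \cite{LM,HL1}, using high-order variations of classical type \cite{Kr}. The new point is to build the shortcut only from directions already taken by the control. The equations of the singular locus then make the endpoint error one order smaller than expected.

\section{Preliminaries}

In this section we fix the notation and collect the facts used later. For background we refer to \cite{ABB}.

\subsection{Length minimizers}
For $v\in\R^r$ put $X_v=\sum v_iX_i$. For a word $I=i_1\dots i_k$ put $|I|=k$ and $X_I=[X_{i_1},[\dots,[X_{i_{k-1}},X_{i_k}]\dots]]$. Let
$$D^j_q=\operatorname{span}\{X_I(q):|I|\le j\}.$$
The structure has \emph{step at most $s$} if $D^s_q=T_qM$ for all $q$.

A \emph{control} is a bounded measurable map $v$ from an interval to $\R^r$. On a compact interval it has \emph{length} $\ell(v)=\int|v|$, and we denote by $\Phi_v$ the flow of $\dot q=X_{v(t)}(q)$ over that interval. The distance $d(p,q)$ is the infimum of $\ell(v)$ over the controls with $\Phi_v(p)=q$.

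\begin{definition}
A \emph{minimizer} is a trajectory $\gamma:[0,T]\to M$ of a control $u$ such that $|u|=1$ a.e.\ and $d(\gamma(a),\gamma(b))=b-a$ for $0\le a\le b\le T$.
\end{definition}

Controls are identified when they agree a.e. Regularity is a local property, and a short arc of a minimizer is a minimizer in a coordinate chart. So we assume that $M$ is an open subset of $\R^n$ and that the step is at most some integer $s$. All estimates are made in a compact neighbourhood of $\gamma$, and the constants $C$ may depend on $\gamma$. There we have \cite{NSW}
\begin{equation}\label{holder}
d(p,q)\le C|p-q|^{1/s}\qquad\text{for $p,q$ close to each other.}
\end{equation}

\begin{remark}\label{noreturn}
A minimizer cannot retrace its path. More precisely, let $\Xi$ be a smooth vector field on a manifold fibred over $M$, whose integral curves project to trajectories of controls of unit norm. Suppose that a minimizer is the projection of a solution of $\dot\mu=\sigma(t)\Xi(\mu)$, where $\sigma$ is measurable with values $\pm1$. For $t>a$ close to $a$ we have $\mu(t)=e^{(\int_a^t\sigma)\Xi}\mu(a)$, so $t-a\le|\int_a^t\sigma|$. Hence $\sigma$ is constant.
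\end{remark}

\subsection{Lifts and singular loci}
Let $q_0=\gamma(0)$ and $P_t=\Phi_{u|[0,t]}$. A \emph{lift} of $\gamma$ is a curve
$$\lambda(t)=\lambda_0\circ(d_{q_0}P_t)^{-1}\in T^*_{\gamma(t)}M,\qquad \lambda_0\ne0 .$$
Put $h_I(\lambda)=\langle\lambda,X_I\rangle$ and $h_I(t)=h_I(\lambda(t))$. A lift solves the Hamiltonian system $\dot\lambda=\sum u_i\vec h_i(\lambda)$. The functions $h_I(t)$ are Lipschitz, and
\begin{equation}\label{deriv}
\dot h_I(t)=\sum_{i=1}^ru_i(t)h_{iI}(t)\qquad\text{a.e.}
\end{equation}

\begin{definition}
The \emph{singular locus of order $j$} is
$$\Lambda^j=\{\lambda\in T^*M:h_I(\lambda)=0\text{ for all }|I|\le j\}.$$
\end{definition}

The lifts contained in $\Lambda^1$ are the abnormal extremals. Those contained in $\Lambda^2$ satisfy the Goh condition.

\subsection{Iterated integrals}
For a control $w$ on a compact interval let
$$S_j(w)=\int_{t_1<\dots<t_j}w(t_1)\otimes\dots\otimes w(t_j)\,dt,\qquad S(w)=1+\sum_{j\ge1}S_j(w).$$
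The pair $S_1(w),S_2(w)$ is determined by the integral $\int w$ and the \emph{area}
$$\mathcal A(w)=\int_{t_1<t_2}w(t_1)\wedge w(t_2)\,dt.$$

Let $e_{i_1}\otimes\dots\otimes e_{i_j}$ act on the coordinate functions as the differential operator $X_{i_1}\cdots X_{i_j}$. Repeated integration gives, for each $N$,
\begin{equation}\label{taylor}
\Phi_w=\mathrm{id}+\sum_{j=1}^NS_j(w)\,\mathrm{id}+O(\ell(w)^{N+1})\qquad\text{in the $C^1$ norm.}
\end{equation}

We use the following classical facts \cite[Chapters 1 and 3]{Re}. Concatenation of controls corresponds to the product of the series $S$, and the reversed control $-w(-t)$ gives the inverse series. The series $\log S(w)$ is a Lie series. Finally, right-nested bracketing multiplies a homogeneous Lie polynomial of degree $j$ by $j$.

If $S_j(w)=0$ for $1\le j<k$, then $S(w)-1$ and $\log S(w)$ agree in degrees less than $2k$. In that case \eqref{taylor} becomes
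\begin{equation}\label{lie}
\Phi_w=\mathrm{id}+\sum_{j=k}^{2k-1}Z_j(w)+O(\ell(w)^{2k}),
\end{equation}
where $Z_j(w)$ is the vector field
\begin{equation}\label{Z}
Z_j(w)=\frac1j\int_{t_1<\dots<t_j}[X_{w(t_1)},[\dots,[X_{w(t_{j-1})},X_{w(t_j)}]\dots]]\,dt .
\end{equation}

For each word $I$ of length $k$, iterated commutators give a piecewise constant control $w^I$ with $S_j(w^I)=0$ for $1\le j<k$ and $Z_k(w^I)=X_I$. For $z\in\R$, let $w^I_z$ be $|z|^{1/k}w^I$, reversed if $z<0$. Its flow depends continuously on $z$, and
\begin{equation}\label{loops}
Z_k(w^I_z)=zX_I,\qquad \ell(w^I_z)\le C|z|^{1/k}.
\end{equation}

\subsection{Minimizers in the free nilpotent group}
In this subsection $r=2$. Let $F$ be the free Carnot group of rank 2 and step $s$, with Lie algebra $V_1\oplus\dots\oplus V_s$, where $V_1=\R^2$. The endpoint in $F$ of a control $v$ is given by $S_1(v),\dots,S_s(v)$. The distance of $F$ is continuous, homogeneous under dilations, and attained.

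A control $v$ with $|v|=1$ is \emph{$F$-minimizing} if its trajectory in $F$ is a minimizer on each compact interval. Its \emph{planar curve} is $x(t)=\int_0^tv$. Iterated integrals are continuous under weak-$*$ convergence of bounded controls. Hence weak-$*$ limits of $F$-minimizing controls are $F$-minimizing.

\begin{lemma}\label{limits}
Let $u$ be the control of a minimizer in $M$, and let $\delta_\nu\to0^+$. Suppose that the controls $u(t_\nu+\delta_\nu\,\cdot)$ converge weakly-$*$ to $v$ on the compact subsets of an open interval. Then $v$ is $F$-minimizing, and the convergence holds in $L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
Let $J=[a,b]\subset[0,T]$ have small length $L$. Let $w$ be a shortest control with the same endpoint in $F$ as $u|_J$. By \eqref{taylor}, $|\Phi_w(\gamma(a))-\gamma(b)|\le CL^{s+1}$. So \eqref{holder} gives $L\le\ell(w)+CL^{1+1/s}$.

The last term disappears after rescaling. Thus, on each compact interval, the distance in $F$ between the endpoints of $v$ is at least the length of the interval. Since $|v|\le1$, it follows that $|v|=1$ and that $v$ is $F$-minimizing. Weak convergence and convergence of the norms imply strong convergence.
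\end{proof}

The next lemma is essentially due to Hakavuori and Le Donne \cite{HL1,HL2}. We reproduce their argument because we need it for half-lines too.

\begin{lemma}\label{strip}
Let $v$ be $F$-minimizing, with planar curve $x$.
\begin{enumerate}
\item If $x$ is contained in a straight line, then $v$ is constant.
\item If $v$ is defined on $\R$ or on a half-line, then $x$ is contained in a strip, and $|x(t)|\to\infty$ as $|t|\to\infty$.
\item If $v$ is piecewise constant, then it is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Remark \ref{noreturn}.

For (2), suppose that $x$ lies in no strip. Let $F_k$ be the quotient of $F$ of step $k$. We show that if $v$ is minimizing in $F_k$, $k\ge2$, then it is minimizing in $F_{k-1}$. By induction it is then minimizing in $F_1=\R^2$, so $x$ is straight, a contradiction.

Suppose that $v|_{[a,b]}$ can be replaced in $F_{k-1}$ by a control shorter by $\delta>0$. In $F_k$ this replacement multiplies the endpoint by a central element $e^W$, $W\in V_k$.

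The set $\{x(t):t\notin[a,b]\}$ lies in no strip, so it contains triangles whose three heights all exceed any given $H$. Indeed, take one vertex $p$, a second vertex tending to infinity in a limit direction $e$, and a third one far from the line $p+\R e$. Let $t_0<t_1<t_2$ be the times of the vertices, and put $\xi_i=x(t_i)-x(t_{i-1})$. Unit vectors have coordinates at most $1/H$ in the basis $\xi_1,\xi_2$. Since $V_k=[V_{k-1},V_1]$, we can write
$$-W=[Y_1,\xi_1]+[Y_2,\xi_2],\qquad Y_i\in V_{k-1},\quad|Y_i|\le C|W|/H.$$

If $g\in F_k$ has planar projection $\xi$ and $Y\in V_{k-1}$, then $e^Yge^{-Y}=ge^{[Y,\xi]}$. So we cancel $e^W$ by inserting paths with increments $e^{Y_i}$ at time $t_{i-1}$ and $e^{-Y_i}$ at time $t_i$, for $i=1,2$. Their total length is at most $C(|W|/H)^{1/(k-1)}$, which is less than $\delta$ for large $H$. This contradicts minimality in $F_k$.

Thus $x$ lies in a strip. Every weak-$*$ limit of $v(R\,\cdot)$ as $R\to\infty$ is $F$-minimizing and has its planar curve in a line. It is constant by (1). Hence $|x(t)|/|t|\to1$.

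For (3), dilate around a jump point. We obtain an $F$-minimizing control on $\R$ that is constant on each half-line. By (2) its two values are parallel, and by (1) they are equal.
\end{proof}

\section{Statement of the result}

From now on $\gamma:[0,T]\to M$ is a minimizer of \eqref{system} and $u$ is its control.

\begin{theorem}\label{thm:main}
If $r=2$ and the step is at most $7$, then $u$ is continuous, so $\gamma$ is of class $C^1$. The control is H\"older continuous with exponent $1/22$ in each of the following cases:
\begin{enumerate}
\item $r$ is arbitrary and the step is at most $5$;
\item $r=2$ and the step is at most $6$;
\item $M$ is a Carnot group of any rank and of step at most $6$.
\end{enumerate}
\end{theorem}

We distinguish two situations, according to whether $\gamma$ has a lift contained in $\Lambda^5$. If it has one, and $r=2$, the control is governed by a pair of switching functions.

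\begin{notation}\label{zetaA}
Let $r=2$. Given a lift and a word $I$, put
$$\zeta_I=\begin{pmatrix}-h_{2I}\\ h_{1I}\end{pmatrix},\qquad
A_I=\begin{pmatrix}-h_{12I}&-h_{22I}\\ h_{11I}&h_{21I}\end{pmatrix}.$$
\end{notation}

\begin{theorem}\label{thm:lift}
Let $r=2$ and $j\ge1$, and suppose that $\gamma$ has a lift $\lambda$ contained in $\Lambda^j$. If $\lambda$ does not meet $\Lambda^{j+1}$, then $u$ is smooth. If $\lambda$ does not meet $\Lambda^{j+2}$, then $u$ is continuous. In the latter case, at each time $t$ such that $\lambda(t)\in\Lambda^{j+1}$, the vector $u(t)$ is an eigenvector of all the matrices $A_I(t)$ with $|I|=j$.
\end{theorem}

\begin{remark}
The case $j=2$ is the main result of \cite{BCJPS}. There the matrix has zero trace, by the Jacobi identity. For $j>2$ this is no longer so, and foci and nodes must be considered as well.
\end{remark}

In the other situation the rank plays no role.

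\begin{theorem}\label{thm:nolift}
If no lift of $\gamma$ is contained in $\Lambda^5$, then $u$ is H\"older continuous on $[0,T]$ with exponent $1/22$.
\end{theorem}

\begin{remark}
An equiregular structure has step at most $n-r+1$. Hence minimizers are $C^{1,1/22}$ in every equiregular sub-Riemannian manifold of dimension at most 7. They are $C^1$ in every Carnot group of dimension at most 8.
\end{remark}

\begin{remark}
By the example of \cite{CLN}, H\"older continuity cannot be improved to smoothness in Theorem \ref{thm:main}. We have not tried to optimize the exponent.

The number 5 comes from the method. A shortcut on an interval of length $L$ leaves a quadratic error of size $L^6$. Removing it with brackets of length $m$ costs $L^{6/m}$, which is negligible with respect to $L$ only if $m\le5$. We do not claim that the bounds on the step are sharp.
\end{remark}

\section{Proof}

We prove Theorem \ref{thm:lift} first, then Theorem \ref{thm:nolift}, and at the end we deduce Theorem \ref{thm:main}.

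\subsection{Proof of Theorem \ref{thm:lift}}

\subsubsection{Blow-up technique}
Let $|I|=j$, and write $\zeta=\zeta_I$, $A=A_I$. Since $h_I\equiv0$, formula \eqref{deriv} gives
\begin{equation}\label{basic}
\zeta(t)\text{ is parallel to }u(t),\qquad\dot\zeta(t)=A(t)u(t)\qquad\text{for a.e. }t.
\end{equation}
Where $\zeta\ne0$ we have $u=\sigma\zeta/|\zeta|$ with $\sigma=\pm1$. Apply Remark \ref{noreturn} to the field $(\zeta_1\vec h_1+\zeta_2\vec h_2)/|\zeta|$ on $T^*M$, where $\zeta_1,\zeta_2$ are the components of $\zeta$. It shows that $\sigma$ is locally constant. So $\lambda$ solves a smooth differential equation there, and $u$ is smooth. This proves the first assertion of the theorem.

Assume now that $\lambda$ does not meet $\Lambda^{j+2}$. The main step is to show that $u$ has one-sided essential limits at every time. After restricting $\gamma$ and possibly reversing it, it is enough to consider $t\to0^+$. There is a word $I$ of length $j$ for which $\zeta(0)$ or $A(0)$ is nonzero. The case $\zeta(0)\ne0$ has just been treated, so we assume
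$$\zeta(0)=0,\qquad A_0:=A(0)\ne0 .$$

Following \cite{AB}, we replace the origin of the $\zeta$-plane by a circle. Put $e_\theta=(\cos\theta,\sin\theta)$. On each component of $\{\zeta\ne0\}$ write $u=e_\theta$ and $\zeta=\rho e_\theta$, where $\rho$ has constant sign. Then \eqref{basic} becomes
\begin{equation}\label{polar}
\left\{\begin{array}{l}
\dot\rho=\langle A(t)e_\theta,e_\theta\rangle,\\[2pt]
\dot\theta=\dfrac1\rho\,\omega(t,\theta),
\end{array}\right.
\qquad\omega(t,\theta):=\det(e_\theta,A(t)e_\theta).
\end{equation}
In the time $\tau$ defined by $dt=\rho\,d\tau$ the singularity disappears. The circle $\{t=\rho=0\}$ is invariant, and the motion on it is $d\theta/d\tau=\omega_0(\theta)$, where $\omega_0=\omega(0,\cdot)$. Its equilibria are the eigenvectors of $A_0$. Since $A$ is Lipschitz, $\omega=\omega_0+O(t)$.

We first study the system with frozen matrix $A_0$. In the time $\tau$, its planar curves are orbits of an affine vector field.

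\begin{lemma}\label{rigid}
Let $f(p)=A_0p+b$ with $b\in\R^2$. Let $v$ be $F$-minimizing on $\R$ or on a half-line $[-c,\infty)$, with planar curve $x$. Suppose that $f(x(t))$ is parallel to $v(t)$ for a.e.\ $t$. In the case of the half-line, suppose also that $f(x(-c))=0$. Then $v$ is constant.
\end{lemma}

\begin{proof}
Consider a component of the set $\{t:f(x(t))\ne0\}$. On it $v=\sigma f(x)/|f(x)|$, and $\sigma$ is constant by Remark \ref{noreturn}, applied in $F$. In the time $\tau$ given by $dt=\sigma|f(x)|\,d\tau$, the curve solves $dx/d\tau=f(x)$.

At a finite end of the component, $x$ tends to a zero of $f$. At an infinite end, $x$ tends to infinity, by Lemma \ref{strip}(2). The flow of $f$ is complete, so in both cases $|\tau|\to\infty$. Thus the component covers a whole orbit of $f$, and this orbit is not periodic. In particular, $A_0$ has no nonzero purely imaginary eigenvalue, because otherwise all orbits would be periodic.

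By Lemma \ref{strip}(2), some nonzero linear function $y$ is bounded on $x$. Along our orbit, $y$ is a linear combination of functions $\tau^ke^{\mu\tau}$, where $\mu$ is $0$ or an eigenvalue of $A_0$. Such a combination is bounded on the whole real line only if it is constant. Hence $x$ is straight on the component, and $v$ is constant there.

The zero set of $f$ is empty, a point or a line. A segment with both ends in this set is contained in it, so there are no bounded components. Therefore there are at most two components, and their complement is an interval, possibly empty, on which $x$ stays in a line. By Lemma \ref{strip}(1), $v$ is piecewise constant. By Lemma \ref{strip}(3), it is constant.
\end{proof}

\begin{lemma}\label{flat}
Let $t_\nu\to0^+$ and $\delta_\nu\to0^+$. Then a subsequence of the controls $u_\nu=u(t_\nu+\delta_\nu\,\cdot)$ converges in $L^2([0,1])$ to a constant.
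\end{lemma}

\begin{proof}
Pass to a subsequence such that $t_\nu/\delta_\nu\to c\in[0,\infty]$ and $u_\nu$ converges weakly-$*$ to a control $v$ on $(-c,\infty)$. By Lemma \ref{limits}, $v$ is $F$-minimizing and the convergence is strong on bounded intervals. We may also assume that one of the following cases holds.

If $|\zeta(t_\nu)|/\delta_\nu\to\infty$, then a subsequence of $\zeta(t_\nu+\delta_\nu t)/|\zeta(t_\nu)|$ converges locally uniformly to a constant unit vector. By \eqref{basic}, $v$ is parallel to this vector, and Lemma \ref{strip}(1) applies.

If $\zeta(t_\nu)/\delta_\nu\to b\in\R^2$, then \eqref{basic} shows that $\zeta(t_\nu+\delta_\nu t)/\delta_\nu$ converges locally uniformly to $b+A_0x(t)$, where $x$ is the planar curve of $v$. This vector is parallel to $v(t)$. If $c<\infty$, it vanishes at $t=-c$, because $\zeta(0)=0$. So Lemma \ref{rigid} applies.
\end{proof}

We now return to \eqref{polar} and treat separately the two possible forms of $A_0$.

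\subsubsection{The case $\omega_0\not\equiv0$}
Here the blown-up circle carries at most four equilibria.

\begin{claim}\label{equil}
The essential limit of $\det(u(t),A_0u(t))$ as $t\to0^+$ is zero.
\end{claim}

\begin{proof}
Almost everywhere on $\{\zeta=0\}$ we have $A(t)u(t)=\dot\zeta(t)=0$, so the determinant is $O(t)$ there.

Suppose that there are times $t_\nu\to0^+$ with $\zeta(t_\nu)\ne0$ and $|\omega_0(\theta(t_\nu))|\ge\kappa>0$. Put $\delta_\nu=|\rho(t_\nu)|$, so that $\delta_\nu\to0$. By \eqref{polar}, there is $\eta\in(0,1]$, independent of $\nu$, such that on $[t_\nu,t_\nu+\eta\delta_\nu]$ we have
$$\tfrac12\delta_\nu\le|\rho|\le2\delta_\nu,\qquad|\dot\theta|\le C/\delta_\nu .$$
Decreasing $\eta$, we also have $|\omega(t,\theta(t))|\ge\kappa/2$ there for large $\nu$. So the rescaled angle $\theta(t_\nu+\delta_\nu t)$ is monotone on $[0,\eta]$, with speed between $\kappa/4$ and $C$. This contradicts Lemma \ref{flat}.
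\end{proof}

Thus every essential cluster value of $u$ at $0^+$ is one of the finitely many equilibria. Suppose that there are two different cluster values, and let $e$ be one of them. Choose $\kappa>0$ such that the other equilibria are at distance more than $3\kappa$ from $e$, and put $E=\{t:|u(t)-e|<\kappa\}$. For a.e.\ small $t\notin E$ we have $|u(t)-e|>2\kappa$.

Both $E$ and its complement have positive measure in every interval $(0,\varepsilon)$. So $(0,\varepsilon)$ contains subintervals in which the density of $E$ is close to $1$, and others in which it is close to $0$. By continuity, it contains one in which the density is $1/2$. Rescaling these intervals as $\varepsilon\to0$, we contradict Lemma \ref{flat}. Hence $u$ has an essential limit at $0^+$.

\subsubsection{The case $\omega_0\equiv0$}
Now $A_0=a\,\mathrm{Id}$ with $a\ne0$, and the whole circle consists of equilibria. For small $t$ the matrix $A(t)$ is invertible, so $\{\zeta=0\}$ has measure zero near $0$.

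On each component of $\{\zeta\ne0\}$ we have $\dot\rho=a+O(t)$. Therefore, near $0$, the function $\rho$ cannot vanish at both ends of a component. Since $\zeta(0)=0$, it follows that $\zeta$ has no other zero near $0$, and that $|\rho(t)|\ge|a|t/2$. As $\omega=O(t)$, the second equation of \eqref{polar} shows that $\dot\theta$ is bounded. So $u$ has a limit at $0^+$.

\subsubsection{Conclusion}
We have shown that $u$ has one-sided essential limits at every $t_0$. If $t_0$ is an interior time, the controls $u(t_0+\delta\,\cdot)$ converge as $\delta\to0^+$ to a piecewise constant control whose values are these two limits. By Lemma \ref{limits} and Lemma \ref{strip}(3), the limits coincide.

The essential limit of $u$ is therefore defined at every time. It is a continuous function, and it equals $u$ at Lebesgue points. So $u$ is continuous.

Finally, let $\lambda(t_0)\in\Lambda^{j+1}$ and $|I|=j$. The vector
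$$\zeta_I(t)=(t-t_0)A_I(t_0)u(t_0)+o(t-t_0)$$
is parallel to $u(t)$. Hence $u(t_0)$ is an eigenvector of $A_I(t_0)$. \qed

\subsection{Proof of Theorem \ref{thm:nolift}}
The rank is now arbitrary.

\begin{notation}
For an interval $J\subset[0,T]$, let $K_J\subset\R^r$ be the smallest closed convex set, symmetric about the origin, that contains $u(t)$ for a.e.\ $t\in J$. Let $\bar u_J$ be the mean value of $u$ on $J$.
\end{notation}

\subsubsection{Restoring the endpoint}
We first show that $u$ is almost the shortest among the controls that have the same integral and area and use no new directions.

\begin{proposition}\label{restore}
Suppose that no lift of $\gamma$ is contained in $\Lambda^5$. Let $t_0\in[0,T]$ and $R\ge1$. There are a neighbourhood $U$ of $t_0$ in $[0,T]$ and a constant $C$ with the following property. If $J\subset U$ is a compact interval of length $L$, and $v:J\to RK_J$ is a control such that
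$$\int_Jv=\int_Ju,\qquad\mathcal A(v)=\mathcal A(u|_J),$$
then $\ell(v)\ge L-CL^{6/5}$.
\end{proposition}

\begin{proof}
\emph{An adapted basis.} Put $W_0=\{0\}$ and
$$W_j=\operatorname{span}\{(d_{q_0}P_t)^{-1}X_I(\gamma(t)):|I|\le j,\ t\in[0,T]\}\subset T_{q_0}M .$$
A lift is contained in $\Lambda^j$ exactly when $\lambda_0$ annihilates $W_j$. So the hypothesis says that $W_5=T_{q_0}M$.

By continuity, $W_j$ does not change if the time $t_0$ is omitted from its definition. Hence there is a basis
$$Y_k=(d_{q_0}P_{t_k})^{-1}X_{I_k}(\gamma(t_k)),\qquad t_k\ne t_0,\quad m_k:=|I_k|\le5,\quad k=1,\dots,n,$$
such that the vectors with $m_k\le j$ form a basis of $W_j$. Let $\lambda_1,\dots,\lambda_n$ be the dual basis, and let $\lambda_k(t)$ be the corresponding lifts. Then
\begin{equation}\label{annih}
\lambda_k(t)\text{ annihilates }D^{m_k-1}_{\gamma(t)}\quad\text{for all }t\in[0,T].
\end{equation}
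Take $U$ so small that it contains none of $t_1,\dots,t_n$. We shall shrink it further, to make $L$ small. Put
$$\beta_k=\max\{3,m_k+1\}.$$

\emph{The error produced by $v$.} Let $J=[a,b]$, and let $w$ be the control $v$ followed by the reversal of $u|_J$. It has values in $RK_J$, its length is at most $2RL$, and $S_1(w)=S_2(w)=0$. Put
$$\Psi_0=P_b^{-1}\circ\Phi_v\circ P_a=P_a^{-1}\circ\Phi_w\circ P_a .$$
By \eqref{lie}, $\Psi_0=\mathrm{id}+O(L^3)$ in the $C^1$ norm near $q_0$, and
$$\langle\lambda_k,\Psi_0(q_0)-q_0\rangle=\sum_{j=3}^5\langle\lambda_k(a),Z_j(w)\rangle+O(L^6).$$
The $j$-th term is $O(L^j)$, and it vanishes for $j<m_k$ by \eqref{annih}.

We claim that the term with $j=m_k$, when present, is $O(L^{j+1})$. Let $|I|=m_k-1$. Along $\lambda_k(t)$ we have $h_I\equiv0$, so $\sum_iu_i(t)h_{iI}(t)=0$ a.e.\ by \eqref{deriv}. The functions $h_{iI}$ are Lipschitz. Hence
$$|\langle\lambda_k(a),[X_p,X_I]\rangle|=\Big|\sum_ip_ih_{iI}(a)\Big|\le CL$$
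when $p=u(t)$, for a.e.\ $t\in J$. By convexity the same holds for all $p\in K_J$. The integrand of \eqref{Z} is a combination, with bounded coefficients, of such brackets $[X_p,X_I]$. This proves the claim, and so
\begin{equation}\label{err0}
|\langle\lambda_k,\Psi_0(q_0)-q_0\rangle|\le CL^{\beta_k}.
\end{equation}

\emph{The correctors.} For small $z\in\R^n$ put
$$\Psi_i=P_{t_i}^{-1}\circ\Phi_{w^{I_i}_{z_i}}\circ P_{t_i},\qquad i=1,\dots,n.$$
By \eqref{lie} and \eqref{loops}, $\Psi_i=\mathrm{id}+O(|z_i|)$ in the $C^1$ norm, and
$$\langle\lambda_k,\Psi_i(q_0)-q_0\rangle=\delta_{ik}z_i+\sum_{m_i<j<2m_i}\langle\lambda_k(t_i),Z_j(w^{I_i}_{z_i})\rangle+O(z_i^2).$$
The $j$-th term of the sum is $O(|z_i|^{j/m_i})$, and it vanishes for $j<m_k$.

Modify $u$ by replacing $u|_J$ with $v$ and inserting $w^{I_i}_{z_i}$ at the time $t_i$, for each $i$. The new trajectory ends at $P_T(q_0+G(z))$, where $q_0+G(z)$ is the image of $q_0$ under the composition of $\Psi_0,\dots,\Psi_n$ in chronological order. The map $G$ is continuous. Put $|z|=\max|z_i|$. The $C^1$ estimates give
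$$G(z)=\sum_{i=0}^n(\Psi_i(q_0)-q_0)+O\big((L^3+|z|)^2\big).$$
Write $G_k=\langle\lambda_k,G\rangle$. There is thus a constant $C_0\ge1$ such that, for small $L$ and $z$,
\begin{equation}\label{G}
|G_k(z)-z_k|\le C_0L^{\beta_k}+C_0(L^3+|z|)^2+C_0\sum_{i=1}^n|z_i|^{\max\{m_i+1,m_k\}/m_i}.
\end{equation}

\emph{The fixed point.} Put $B=6C_0$, and let $Q$ be the box defined by
$$|z_k|\le BL^{\beta_k}\quad\text{if }m_k\le4,\qquad|z_k|\le B^3L^6\quad\text{if }m_k=5 .$$
On $Q$ the last sum in \eqref{G} is $o(L^{\beta_k})$ as $L\to0$. Indeed, its $i$-th term is at most a constant times $L$ to the power $\beta_i\max\{m_i+1,m_k\}/m_i$. If $m_i\ge m_k$, this power is greater than $\beta_i\ge\beta_k$. If $m_i<m_k$, it is at least $m_k(1+1/m_i)>m_k+1=\beta_k$.

For small $L$ we have $|z|\le BL^3$ on $Q$, so the middle term of \eqref{G} is at most $4C_0B^2L^6$. This is $o(L^{\beta_k})$ if $m_k\le4$. Since $C_0<B$ and $C_0+4C_0B^2<B^3$, the map $z\mapsto(z_k-G_k(z))_k$ sends $Q$ into itself when $L$ is small enough. By Brouwer's theorem, $G(z)=0$ for some $z\in Q$.

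For this $z$ the modified control joins $\gamma(0)$ to $\gamma(T)$, so its length is at least $T$. As $\beta_k/m_k\ge6/5$ for all $k$, \eqref{loops} gives
$$T\le T-L+\ell(v)+C\sum_k|z_k|^{1/m_k}\le T-L+\ell(v)+CL^{6/5}.\qedhere$$
\end{proof}

\subsubsection{The shortcut}
We straighten the control on a short interval, and recover the lost area by a small oscillation spread over a longer one.

\begin{lemma}\label{cut}
There is a constant $R\ge1$, depending only on $r$, with the following property. Let $J'\subset J\subset[0,T]$ be compact intervals of lengths $\varepsilon$ and $L$. Then there is a control $v:J\to RK_J$, with the same integral and area as $u|_J$, such that
$$\ell(v)\le L-\frac12\int_{J'}|u-\bar u_{J'}|^2+R\,\frac{\varepsilon^2}L .$$
\end{lemma}

\begin{proof}
Let $J=[a,b]$. Define $\tilde u:J\to K_J$ to be $\bar u_{J'}$ on $J'$ and $u$ elsewhere, and put $\tilde x(t)=\int_a^t\tilde u$. Then
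$$\int_J\tilde u=\int_Ju,\qquad\int_J|\tilde u|^2=L-\int_{J'}|u-\bar u_{J'}|^2,\qquad\mathcal A(u|_J)-\mathcal A(\tilde u)=\mathcal A(u|_{J'}).$$
The bivector $2\varepsilon^{-2}\mathcal A(u|_{J'})$ is a mean value of $u(t_1)\wedge u(t_2)$. So it lies in the convex hull of the compact set $\{p\wedge p':p,p'\in K_J\}$. By Carath\'eodory's theorem,
$$\mathcal A(u|_{J'})=\varepsilon^2\sum_{j=1}^Np_j\wedge p_j',\qquad p_j,p_j'\in K_J,\quad N=\tbinom r2+1 .$$

Fix disjoint sets $\mathcal N_1,\dots,\mathcal N_N$, each consisting of $2r+1$ positive integers. For each $j$ choose complex coefficients $c_k$ so that
$$\varphi_j(t)=\sum_{k\in\mathcal N_j}c_ke^{2\pi ik(t-a)/L}$$
is orthogonal in $L^2(J)$ to the $2r$ components of $\tilde u$ and $\tilde x$. These are $2r$ linear conditions on $2r+1$ unknowns, so we can also require
$$\sum_{k\in\mathcal N_j}\frac{|c_k|^2}{2\pi k}=1 .$$
Then $|\varphi_j|$ is bounded by a constant depending only on $r$. Put
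$$\psi=\frac\varepsilon L\sum_{j=1}^N(p_j\operatorname{Re}\varphi_j+p_j'\operatorname{Im}\varphi_j),\qquad v=\tilde u+\psi .$$
The control $v$ has values in $RK_J$ for a suitable $R=R(r)$, and $\int_J\psi=0$.

On $[0,1]$, the control $p\cos(2\pi kt+\vartheta)+p'\sin(2\pi kt+\vartheta)$ has area $p\wedge p'/(2\pi k)$, and different frequencies give no mixed terms. Hence $\mathcal A(\psi)=\varepsilon^2\sum p_j\wedge p_j'$. The mixed terms in $\mathcal A(\tilde u+\psi)$ are
$$\int_J\tilde x\wedge\psi\qquad\text{and}\qquad\int_J\psi\wedge(\tilde x(b)-\tilde x),$$
and both vanish by orthogonality. So $\mathcal A(v)=\mathcal A(u|_J)$.

Finally, $\int_J\langle\tilde u,\psi\rangle=0$ and $\int_J|\psi|^2\le C(r)\varepsilon^2/L$. The bound on $\ell(v)$ follows from $|v|\le\frac12(1+|v|^2)$, after increasing $R$.
\end{proof}

Take $R$ from Lemma \ref{cut}. Given $t_0\in[0,T]$, take $U$ from Proposition \ref{restore}; we may assume that it is a compact interval. Every subinterval $J'\subset U$ of small length $\varepsilon$ is contained in an interval $J\subset U$ of length $L=\varepsilon^{10/11}$. The two statements together give
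$$\frac1\varepsilon\int_{J'}|u-\bar u_{J'}|^2\le\frac C\varepsilon\Big(\frac{\varepsilon^2}L+L^{6/5}\Big)=2C\varepsilon^{1/11}.$$
By Campanato's criterion \cite{Ca}, a function whose mean square oscillation on all short subintervals is $O(\varepsilon^{2\alpha})$, with $0<\alpha\le1$, is $\alpha$-H\"older. So $u$ is $1/22$-H\"older on $U$. By compactness the same is true on $[0,T]$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
If no lift of $\gamma$ is contained in $\Lambda^5$, Theorem \ref{thm:nolift} gives all the assertions. This is always the case if the step is at most 5, because $\Lambda^5$ is then the zero section. This proves (1).

Let $r=2$, and suppose that some lift is contained in $\Lambda^5$. We apply Theorem \ref{thm:lift} with $j=5$. If the step is at most 7, the lift does not meet $\Lambda^7$, so $u$ is continuous. If the step is at most 6, it does not meet $\Lambda^6$, so $u$ is smooth. This proves the first assertion and (2).

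For (3), translate $\gamma$ so that it starts at the identity. Let $V$ be the linear span of $K_{[0,T]}$ in the first layer, and let $\mathfrak h=\mathfrak h_1\oplus\dots\oplus\mathfrak h_6$ be the graded subalgebra generated by $\mathfrak h_1=V$. The curve $\gamma$ lies in the corresponding Carnot subgroup, and it is a minimizer there for the induced norm on $V$.

Suppose that, in this subgroup, $\gamma$ has a lift contained in $\Lambda^5$. In the left trivialization this lift vanishes on $\mathfrak h_1\oplus\dots\oplus\mathfrak h_5$. By \eqref{deriv}, its restriction to $\mathfrak h_6$ is a constant covector $\mu$, and $\mu\ne0$. Again by \eqref{deriv}, $\langle\mu,[u(t),Y]\rangle=0$ for a.e.\ $t$ and all $Y\in\mathfrak h_5$. Hence $\mu$ annihilates $[V,\mathfrak h_5]=\mathfrak h_6$, a contradiction. So Theorem \ref{thm:nolift} applies in the subgroup. \qed

\end{document}
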